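\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\USp}{\mathrm{USp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Asymptotics of the Mertens function for hyperelliptic curves of large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the typical and the maximal size of the summatory M\"obius function $M_C(X)$ of a random hyperelliptic curve of large genus $g$ over $\mathbb F_q$, when $q\to\infty$ first. We prove that 1) $(\log\min(g,X))^{1/4}q^{-X/2}M_C(X)$ converges in law to an explicit mixture of Gaussians, whatever the relative growth of $g$ and $X$, and that 2) $g^{-1/4}\limsup_X q^{-X/2}|M_C(X)|$ converges in law to the mass of a Gaussian multiplicative chaos. The first result gives a limit law for the beyond square-root cancellation conjectured by Harper, in the symplectic random matrix setting. Together with the second we prove a conjecture of Cha.
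\end{abstract}

\section{Introduction and main results}

Let $C$ be a smooth projective curve of genus $g\geq1$ over a finite field $\mathbb F_q$ of odd order, and let $\mu$ be the M\"obius function on its effective divisors. This paper concerns the size, for large $g$, of the Mertens function
\[
M_C(X)=\sum_{\deg D<X}\mu(D),\qquad X=1,2,\dots
\]
The zeta function of $C$ is $\det(I-\sqrt q\,uU_C)/((1-u)(1-qu))$, where $U_C\in\USp(2g)$ is defined up to conjugation. For $U\in\USp(2g)$ with eigenvalues $e^{\pm i\theta_1},\dots,e^{\pm i\theta_g}$, $\theta_j\in[0,\pi]$, we write
\[
F(z)=\frac1{\det(I-zU)}=\sum_{n\geq0}h_n(U)z^n,\qquad h_n(U)=\Tr\mathrm{Sym}^nU.
\]
Since the generating series of $\mu$ is the reciprocal of the zeta function,
\begin{equation}\label{Mh}
q^{-X/2}M_C(X)=-h_{X-2}(U_C)+q^{-1/2}h_{X-1}(U_C),\qquad X\geq2.
\end{equation}
When the eigenvalues are simple, we set
\begin{equation}\label{aj}
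a_j=\Big|\partial_\theta\det(I-e^{-i\theta}U)\big|_{\theta=\theta_j}\Big|^{-1},\qquad
\varphi=2\sum_{j=1}^ga_j,\qquad S=2\sum_{j=1}^ga_j^2 .
\end{equation}
The curve is said to satisfy LI if $\pi,\theta_1,\dots,\theta_g$ are linearly independent over $\mathbb Q$. In that case, by partial fractions and the Kronecker--Weyl theorem, the sequence \eqref{Mh} has a limiting distribution $\nu_C$. It is the law of $\sum_j2r_j\cos v_j$, where $r_j=|1-q^{-1/2}e^{i\theta_j}|a_j$ and the $v_j$ are independent and uniform on $[0,2\pi]$, see \cite{Cha}. Moreover,
\begin{equation}\label{Bsigma}
B(C):=\limsup_{X\to\infty}q^{-X/2}|M_C(X)|=2\sum_jr_j,\qquad \sigma_C^2:=\mathrm{Var}(\nu_C)=2\sum_jr_j^2 .
\end{equation}

We denote by $\langle\cdot\rangle_{g,q}$ the average over the curves $y^2=P(x)$, with $P\in\mathbb F_q[x]$ monic and squarefree of degree $2g+1$. The limit $q\to\infty$ is always taken along the powers of a fixed odd prime power. In this limit $U_C$ equidistributes with respect to Haar measure \cite[Theorem 10.8.2]{KS}, and the proportion of curves satisfying LI tends to $1$ (Chavdarov and Kowalski, see \cite[Theorem 3.1]{Cha}). The values given to $B(C)$, $\sigma_C$ and $\nu_C$ on the remaining curves are therefore irrelevant below. Writing $\Rightarrow$ for convergence in law, we have for fixed $g$ and $X$
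\begin{equation}\label{equi}
\big(q^{-X/2}M_C(X),\,B(C),\,\sigma_C^2,\,\max_j r_j\big)\Rightarrow\big(-h_{X-2},\,\varphi,\,S,\,\max_j a_j\big),\qquad\mbox{as }q\to\infty,
\end{equation}
with $U$ Haar distributed. We now review what is known as $g\to\infty$.

Consider first the maximal size. For the classical Mertens function, Gonek conjectured that the maximal order of $|M(x)|/\sqrt x$ is $(\log\log\log x)^{5/4}$, see \cite{Ng}. The exponent is tied to the negative moments of $\zeta'$ at the zeros, which were modelled by random matrices in \cite{HKO}. Cha \cite{Cha} took up the question for curves. He identified a truncated average of $B(C)$ with $\int\varphi\,dU$, and expressed this integral through Hankel determinants with a Fisher--Hartwig singularity. From the asymptotics of Deift, Its and Krasovsky \cite{DIK} he conjectured that it is asymptotic to an explicit multiple of $g^{1/4}$. Humphries \cite{Hum} proved that, for fixed $g$, the limiting proportion of curves with $B(C)\leq\beta$ is $0$ if $\beta\leq1$ and lies in $(0,1)$ if $\beta>1$.

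Consider next the typical size. Harper proved that sums of random multiplicative functions have better than square-root cancellation \cite{Har1}. He conjectured the same for M\"obius sums twisted by characters, even when the length is a large power of the conductor \cite{Har2}. For random multiplicative functions, the limit law was found by Gorodetsky and Wong \cite{GW}. The Gaussian model, which corresponds to letting the matrix size tend to infinity before $n$, is studied in \cite{SZ,AN}. Wang and Xu \cite{WX} formulated Harper's conjecture for $h_n(U)$ with $U\in\mathrm U(N)$. Verreault and Xu \cite{VX} recently proved it, in the form $\E|h_n(U)|\to0$ as $\min(n,N)\to\infty$. Their theorem gives neither a rate nor a limit law.

Our contribution is to obtain the limit laws for both questions. Let $\mathcal N$, $\mathsf u$ and $\mathsf g$ be independent, with $\mathcal N$ standard normal, $\mathsf u$ uniform on $(0,1)$, and $\mathsf g$ of density $\sqrt x\,e^{-x}/\Gamma(3/2)$ on $(0,\infty)$. Define
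\begin{equation}\label{V}
\mathcal V=\frac1{2\sqrt\pi\,\mathsf u\,\mathsf g},\qquad\mbox{so that}\qquad
\E\mathcal V^p=\frac{\Gamma(\frac32-p)}{(2\sqrt\pi)^{p}(1-p)\Gamma(\frac32)},\quad p<1 .
\end{equation}
In the three theorems, $f$ is an arbitrary bounded continuous function.

\begin{theorem}\label{thm1}
Let $U$ be Haar distributed on $\USp(2N)$. As $\min(n,N)\to\infty$,
\begin{equation}\label{main}
\big(\log\min(n,N)\big)^{1/4}\,h_n(U)\Rightarrow\sqrt{\mathcal V}\,\mathcal N .
\end{equation}
Consequently,
\[
\lim_{\min(g,X)\to\infty}\ \lim_{q\to\infty}\Big\langle f\Big(\big(\log\min(g,X)\big)^{1/4}q^{-X/2}M_C(X)\Big)\Big\rangle_{g,q}=\E f\big(\sqrt{\mathcal V}\mathcal N\big).
\]
\end{theorem}

\begin{theorem}\label{thm2}
We have
\begin{align*}
&\lim_{g\to\infty}\lim_{q\to\infty}\big\langle f\big(\sqrt{\log g}\;\sigma_C^2\big)\big\rangle_{g,q}=\E f(\mathcal V),\\
&\lim_{g\to\infty}\limsup_{q\to\infty}\Big\langle\sup_{x\in\mathbb R}\big|\nu_C((-\infty,\sigma_Cx])-\PP(\mathcal N\leq x)\big|\Big\rangle_{g,q}=0 .
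\end{align*}
\end{theorem}

Let $G$ be the Barnes function. For $0<\gamma<\sqrt2$, let $\mathcal M_\gamma$ be the Gaussian multiplicative chaos on $(0,\pi)$ associated with the covariance $-\log|2\cos\theta-2\cos\theta'|$, see Section \ref{app}.

\begin{theorem}\label{thm3}
Cha's conjecture holds: as $g\to\infty$,
\begin{equation}\label{cha}
\int_{\USp(2g)}\varphi\,dU\sim\sqrt2\,G(\tfrac12)^2\,\frac{\Gamma(\frac58)\Gamma(\frac12)}{\Gamma(\frac98)}\;g^{1/4}.
\end{equation}
Furthermore,
\[
\lim_{g\to\infty}\lim_{q\to\infty}\big\langle f\big(g^{-1/4}B(C)\big)\big\rangle_{g,q}
=\E f\Big(2^{1/4}G(\tfrac12)^2\int_0^\pi(2\sin\theta)^{1/4}\mathcal M_{1/\sqrt2}(d\theta)\Big).
\]
\end{theorem}

\begin{remark}
The limit in Theorem \ref{thm3} is almost surely positive, and its moments are given by \eqref{RZ} with $b=\frac12$, $\omega=\frac14$. Thus, for each $\beta>0$, the proportion of curves with $B(C)\leq\beta$ tends to $0$ as $g\to\infty$. By Theorem \ref{thm2}, most curves nevertheless satisfy $|M_C(X)|\leq\beta q^{X/2}$ for a proportion $1-o(1)$ of all $X$.
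\end{remark}

\begin{remark}
The Haar averages of $h_n^2$ and $S$ are exactly $1$, so second moments do not detect the logarithms in Theorems \ref{thm1} and \ref{thm2}. The variable $\pi\mathcal V$ is distributed as the total mass of the critical chaos.
\end{remark}

\begin{remark}
All our arithmetic statements take $q\to\infty$ first. We prove nothing about fixed $q$.
\end{remark}

\subsection{Outline}

Let $V_n$ be the normalised squared gradient of $h_n$ on the group. Let $T$ be the normalised mean square of $F$ on the unit circle, after the high frequencies of $\log F$ have been removed. The proof of Theorem \ref{thm1} consists of the reductions
\[
h_n\ \mapsto\ V_n\ \mapsto\ T\ \mapsto\ T\mbox{ with Gaussian traces}\ \mapsto\ \mathcal V .
\]
Section \ref{sec2} collects formulas for Haar averages, and Section \ref{sec3} contains two differential identities. The first expresses $V_n$ as a quadratic form in $h_0,\dots,h_{2n}$, and such forms are compared with $T$ in Section \ref{sec4}. The second deforms the traces of $U$ into Gaussian variables, and is integrated in Section \ref{sec5}. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec6}, and Theorem \ref{thm3} in Section \ref{sec7}. The Gaussian model is treated in the appendix.

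The first reduction is Stein's method for eigenfunctions of the Laplacian, due to Meckes \cite{Mec}, which we use with a random variance. The truncation in Section \ref{sec4} is the barrier method of \cite{AS,Ber,Har1}. That moments of $F$ are Gaussian, even with weights depending on the first traces, was exploited for $\mathrm U(N)$ in \cite{Gor,VX}. Section \ref{sec5} combines loop equations, as in \cite{Joh}, with Gaussian interpolation for a smooth maximum, as in \cite{CCK}. Section \ref{sec7} uses the $L^2$ method of Webb \cite{Webb}, applied to $\USp(2N)$ in \cite{FK}. For critical chaos in the circular $\beta$-ensembles, see \cite{LNPZ}.

\section{Haar averages and determinants}\label{sec2}

From now on $N=g$, $\E_N$ and $\PP_N$ refer to Haar measure on $\USp(2N)$, and $\Theta=\{\theta_1,\dots,\theta_N\}$. We write $A\lesssim A'$ for $A=O(A')$, and
\[
s(\theta)=2\sin\theta,\qquad d(\theta,\theta')=|2\cos\theta-2\cos\theta'|,\qquad Z(\theta)=\prod_jd(\theta,\theta_j)=|\det(I-e^{i\theta}U)|.
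\]
If $\|u\|$ is the distance from $u$ to $2\pi\mathbb Z$, then for $0\leq a<b\leq\infty$ and $0<\rho\leq1$,
\begin{equation}\label{trig}
\Big|\sum_{a<m\leq b}\frac{\rho^me^{imu}}m\Big|\lesssim\frac1{(a+1)\|u\|},\qquad\sum_{a<m\leq b}\frac{\cos mu}m\geq-O(1).
\end{equation}
The first bound is summation by parts. It implies the second, as the terms with $m\|u\|\leq1$ are positive.

\subsection{Weyl's formulas}

The density of $(\theta_1,\dots,\theta_N)$ on $[0,\pi]^N$ is $\Delta^2/(N!(2\pi)^N)$, where $\Delta=\prod_js(\theta_j)\prod_{j<k}(2\cos\theta_j-2\cos\theta_k)$. The one-point function is $\frac2\pi\sum_{k\leq N}\sin^2k\theta\leq N$. Singling out one angle gives
\begin{equation}\label{palm}
\E_N\sum_j\Phi(\theta_j,\Theta)=\frac1{2\pi}\int_0^\pi\E_{N-1}\big[s(\theta)^2Z(\theta)^2\,\Phi(\theta,\Theta\cup\{\theta\})\big]d\theta .
\end{equation}
Since $a_j^{-1}=s(\theta_j)\prod_{k\neq j}d(\theta_j,\theta_k)$, it follows that
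\begin{equation}\label{palm2}
\E_N\sum_j2a_j^2\,\Phi(\theta_j,\Theta)=\frac1\pi\int_0^\pi\E_{N-1}\Phi(\theta,\Theta\cup\{\theta\})\,d\theta,\qquad\mbox{and in particular }\E_NS=1 .
\end{equation}
With $\lambda,\lambda'$ running over the $2N$ eigenvalues, partial fractions give
\begin{equation}\label{pf}
h_r=\sum_\lambda\alpha_\lambda\lambda^r,\qquad\alpha_\lambda=\prod_{\lambda'\neq\lambda}(1-\lambda'/\lambda)^{-1},\qquad\alpha_\lambda^2=-a_j^2\lambda^{2N}\ \mbox{ for }\lambda=e^{\pm i\theta_j}.
\end{equation}
Finally, $h_n$ is an irreducible character, so $\E_Nh_n^2=1$.

\subsection{Comparison with Gaussian traces}

Let $p_m=\Tr U^m$. Let $\eta_m$ be $1$ for even $m$ and $0$ for odd $m$, and set $y_m=p_m+\eta_m$ for $m\geq1$ and $y_0=0$. The one-point function gives $\E_Ny_m=0$ for $m\leq2N$. We write $\E_\infty$ and $\PP_\infty$ for the model in which $y_m=\sqrt m\,\xi_m$, with $\xi_m$ independent standard normal variables. In both models $F(z)=\exp\sum_mp_mz^m/m$.

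By Heine's formula, $\E_N\prod_jw(\theta_j)$ is a ratio of Hankel determinants in the variable $\cos\theta$. Equivalently, it equals $\det(w_{j-k}-w_{j+k})_{j,k=1}^N$, where $w_k$ are the Fourier coefficients of the even function $w$. We use the following identity of Basor and Ehrhardt \cite{BE} for these determinants. If $Y=\sum_{m\geq1}c_mp_m$, with $c_m\in\mathbb C$ decaying exponentially, then
\begin{equation}\label{BO}
\E_Ne^Y=\det\big(I-(b_{j+k})_{j,k>N}\big)\,\E_\infty e^Y,\qquad b(z)=\sum_{k\in\mathbb Z}b_kz^k=\exp\sum_{m\geq1}c_m(z^{-m}-z^m).
\end{equation}

Up to the end of Section \ref{sec6}, we work with a parameter $R\leq N$ which tends to infinity, and
\begin{equation}\label{param}
\ell=\log R,\qquad K=\mbox{the largest power of $2$ not exceeding }R\ell^{-12}.
\end{equation}
All estimates are uniform in $N\geq R$. We fix a function $\chi:\mathbb R\to[0,1]$ of Gevrey class $2$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Fourier inversion for $e^x\chi(x)$ gives, for some $c>0$,
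\begin{equation}\label{chi}
\chi(x)=\int_{\mathbb R}v(t)e^{(it-1)x}dt,\qquad|v(t)|\lesssim e^{-c|t|^{1/2}}.
\end{equation}

\begin{lemma}\label{transfer}
Let $r\leq4\ell$, and let $Y_0,\dots,Y_r$ be of the form $c_0+\sum_{m=1}^Kc_mp_m$ with $|c_0|\leq10\ell$ and $|c_m|\leq10/m$. Assume that $Y_1,\dots,Y_r$ have real coefficients. Let $k\leq4$ and $|z_1|,\dots,|z_k|\leq1-R^{-2}$. Then
\[
(\E_N-\E_\infty)\Big[e^{Y_0}\prod_{i=1}^kF(z_i)\prod_{j=1}^r\chi(Y_j)\Big]=O(e^{-\ell^3}).
\]
\end{lemma}

\begin{proof}
First consider $e^Y=\exp(\sum_{m\leq K}c_mp_m)\prod_iF(z_i)$, with at most $8$ factors $F$ and $\sum|c_m|\lesssim\ell^{10}$. The factor $F(z_i)$ contributes $(1-z_iz)/(1-z_i/z)$ to $b(z)$. Hence $b$ is analytic for $1\leq|z|<\infty$, and $|b|\leq e^{O(\ell^{10})}$ on $|z|=e^{1/K}$. By Cauchy's estimate, the trace norm of the matrix in \eqref{BO} is at most
\[
\sum_{j,k>N}|b_{j+k}|\leq e^{O(\ell^{10})-2N/K}.
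\]
Since $N/K\geq\ell^{12}$, we obtain
\begin{equation}\label{BO2}
\E_Ne^Y=\big(1+O(e^{-\ell^{12}})\big)\E_\infty e^Y .
\end{equation}
Now insert \eqref{chi} for each factor $\chi$. We must integrate the expectations of
\[
W_t=e^{Y_0+\sum_j(it_j-1)Y_j}\prod_iF(z_i)
\]
against $\prod_jv(t_j)dt_j$. The modulus $|W_t|$ does not depend on $t$. Under $\PP_\infty$ its logarithm is Gaussian, with mean and variance $O(\ell^3)$. By \eqref{BO2}, $|W_t|^2$ therefore has mean at most $e^{O(\ell^3)}$ in both models. The region $\max|t_j|>\ell^8$ thus contributes at most $e^{O(\ell^3)-c\ell^4/2}$. On its complement, \eqref{BO2} applies to $W_t$ and bounds the difference by $e^{O(\ell^3)-\ell^{12}}$.
\end{proof}

\begin{lemma}\label{sup}
Let $Y(\theta,\theta')$ be a trigonometric polynomial of degree at most $K$ in each variable. Suppose that its value at each point is a linear form $\sum_{m\leq2K}c_my_m$ with $\sum m|c_m|^2\leq\sigma^2$. Then $\E_N\max|Y|^2\lesssim\sigma^2\ell$.
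\end{lemma}

\begin{proof}
Let the $c_m$ be real and let $w=\exp(2\sum c_m\cos m\theta)$. Compress multiplication by $w$ to the trigonometric polynomials of degree at most $N$. The determinant is a Toeplitz determinant. It is at most $\exp\sum mc_m^2$, since these determinants increase to their limit in the strong Szeg\H o theorem.

This determinant factors over odd and even polynomials, and the odd factor is $\E_N\exp\sum c_mp_m$. By Jensen's inequality in an eigenbasis, the logarithm of the even factor is at least the trace of $\log w$ on the even polynomials. As $\log w$ has mean zero, this is minus its trace on the odd polynomials, that is $-\E_N\sum c_mp_m$. Therefore
\[
\E_N\exp\sum c_my_m\leq\exp\sum mc_m^2 .
\]
By Bernstein's inequality, $\max|Y|$ is at most twice the maximum over a grid of $O(K^2)$ points. The lemma follows from the usual bound on a maximum of sub-Gaussian variables.
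\end{proof}

\section{Differential identities}\label{sec3}

\subsection{An identity for $h_n$}

Let $\nabla$ be the gradient in $(\theta_1,\dots,\theta_N)$, and put
\[
e_n=n(n+2N),\qquad V_n=|\nabla h_n|^2/e_n .
\]

\begin{lemma}
For every Lipschitz function $\Phi$ on $[0,\pi]^N$,
\begin{equation}\label{stein}
\E_N[h_n\Phi]=e_n^{-1}\E_N[\nabla h_n\cdot\nabla\Phi].
\end{equation}
Moreover,
\begin{equation}\label{carre}
e_nV_n=2\sum_{r=0}^{n-1}(N+r)h_r^2+nh_n^2-2\sum_{k=1}^nk\,h_{n+k}h_{n-k}.
\end{equation}
\end{lemma}

\begin{proof}
By the Weyl character formula, $\Delta$ and $h_n\Delta$ are multiples of $\det(\sin k\theta_j)$, with $k$ in $\{1,\dots,N\}$ and in $\{1,\dots,N-1,N+n\}$ respectively. Both are eigenfunctions of the Laplacian, so $\operatorname{div}(\Delta^2\nabla h_n)=-e_n\Delta^2h_n$. Since $\Delta$ vanishes on the boundary, integration by parts gives \eqref{stein}.

Let $x=z+1/z$, $x'=w+1/w$ and $x_j=2\cos\theta_j$. Then $\partial_{\theta_j}\log F(z)=-2\sin\theta_j/(x-x_j)$, and
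\begin{gather*}
\frac{4-x_j^2}{(x-x_j)(x'-x_j)}=-1+\frac1{x'-x}\Big(\frac{4-x^2}{x-x_j}-\frac{4-x'^2}{x'-x_j}\Big),\\
\sum_j\frac{4-x^2}{x-x_j}=(z-z^{-1})\big(N+z\partial_z\log F(z)\big).
\end{gather*}
Summing the first identity over $j$, we find
\[
\nabla F(z)\cdot\nabla F(w)=\Big[\frac{2Nzw}{1-zw}+\frac{1+zw}{2(1-zw)}(z\partial_z+w\partial_w)-\frac{z+w}{2(z-w)}(z\partial_z-w\partial_w)\Big]F(z)F(w).
\]
The coefficient of $z^nw^n$ is \eqref{carre}.
\end{proof}

\subsection{Differential identity with respect to $t$}

Let $y=(y_m)$ come from a Haar matrix, and let $\hat y$ be independent with law $\PP_\infty$. Put $y^t=\sqrt t\,y+\sqrt{1-t}\,\hat y$ and
\[
Q_m=\sum_{r=1}^{m-1}y_ry_{m-r}-\frac m2\eta_m .
\]

\begin{lemma}
Let $\Psi$ be a smooth function of $y_1,\dots,y_K$ with bounded first and second derivatives. For $0<t<1$,
\begin{equation}\label{dt}
\partial_t\E\Psi(y^t)=\frac1{4N+2}\,\E\Big[\sum_{m,k\leq K}k(y_{|m-k|}-y_{m+k})\,\partial_m\partial_k\Psi(y^t)-\frac1{\sqrt t}\sum_{m\leq K}Q_m\,\partial_m\Psi(y^t)\Big].
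\end{equation}
\end{lemma}

\begin{proof}
Consider the vector field $\mathbf v=(2\sin m\theta_j)_{j\leq N}$. With $\alpha,\alpha'$ running over the $2N$ angles $\pm\theta_j$,
\[
\Delta^{-2}\operatorname{div}(\Delta^2\mathbf v)=mp_m+\sum_\alpha\sin m\alpha\,\cot\alpha+\frac12\sum_{\alpha\neq\alpha'}(\sin m\alpha-\sin m\alpha')\cot\frac{\alpha-\alpha'}2 .
\]
Expand the summands as finite geometric series. The second term becomes $p_m+\sum_{r=1}^{m-1}p_{|m-2r|}$, where $p_0=2N$. The third becomes $(2N-m)p_m+\sum_{r=1}^{m-1}p_rp_{m-r}$. In terms of $y$, the total is $(2N+1)y_m+Q_m$. Also,
\[
\mathbf v\cdot\nabla y_k=-k\big((2N+1)\delta_{mk}+y_{|m-k|}-y_{m+k}\big).
\]
Integrating $\operatorname{div}(\Phi\Delta^2\mathbf v)$ for a function $\Phi$ of $y_1,\dots,y_K$, we obtain
\[
\E_N[y_m\Phi]=m\,\E_N[\partial_m\Phi]+\frac1{2N+1}\E_N\Big[\sum_{k\leq K}k(y_{|m-k|}-y_{m+k})\partial_k\Phi-Q_m\Phi\Big].
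\]
For $\hat y$ the same formula holds without the last term. We apply both formulas in
\[
\partial_t\E\Psi(y^t)=\frac12\sum_m\E\Big[\Big(\frac{y_m}{\sqrt t}-\frac{\hat y_m}{\sqrt{1-t}}\Big)\partial_m\Psi(y^t)\Big].
\]
The terms $m\,\E\partial_m^2\Psi$ cancel, which leaves \eqref{dt}.
\end{proof}

\section{Asymptotic analysis of the quadratic sums}\label{sec4}

For $k\in\mathcal K=\{1,2,4,\dots,K\}$, define
\[
L_k(\theta)=\sum_{m\leq k}\frac{p_me^{im\theta}}m,\qquad w_k(\theta)=2\re L_k(\theta)-2\log k,\qquad\kappa_k=\exp\sum_{m\leq k}\frac1m .
\]
A Gaussian computation gives
\begin{equation}\label{mean}
\E_\infty e^{2\re L_k(\theta)}=\kappa_k\exp\sum_{k/2<m\leq k}\frac{\cos2m\theta}m\asymp k .
\end{equation}
By Lemma \ref{transfer}, the Haar average is also of order $k$. The purpose of this section is to compare the sums in \eqref{carre} with
\begin{equation}\label{T}
T=\frac1{\pi\kappa_K}\int_0^\pi e^{2\re L_K(\theta)}d\theta .
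\end{equation}

\subsection{The barrier}

Let
\[
\mathcal B=\max_{k\in\mathcal K}\max_\theta\,\max\big(w_k(\theta)-4\log\ell,\ |L_k(\theta)|-\ell^2\big),\qquad\mathcal E=\{\mathcal B\leq0\}.
\]

\begin{lemma}\label{event}
We have $\PP_N(\mathcal B\leq-1)\to1$.
\end{lemma}

\begin{proof}
Fix $k$. Lemma \ref{sup} gives $\E_N\max|L_k|^2\lesssim\ell^2$, so $\max|L_k|\leq\ell^2-1$ outside an event of probability $O(\ell^{-2})$. In that case $|L_k'|\leq k\ell^2$ by Bernstein's inequality, and hence
\[
\max_\theta e^{w_k(\theta)}\lesssim k\ell^2\int_0^\pi e^{w_k(\theta)}d\theta .
\]
The right-hand side has mean $O(\ell^2)$. By Markov's inequality, $\max w_k>4\log\ell-1$ has probability $O(\ell^{-2})$. There are $O(\ell)$ values of $k$.
\end{proof}

We localise this event by means of
\[
\Xi_0(\theta)=\prod_{k\in\mathcal K}\chi\big(w_k(\theta)-4\log\ell\big),\qquad\Xi(\theta)=\Xi_0(\theta)\,\chi\big(w_K(\theta)+\ell^{1/4}\big).
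\]
On $\mathcal E$ we have $\Xi_0\equiv1$.

\begin{lemma}
Uniformly in $\theta,\theta'\in[0,\pi]$,
\begin{align}
\E_\infty\big[e^{2\re L_K(\theta)}(\Xi_0-\Xi)(\theta)\big]&\lesssim K\ell^{-3/4}\log\ell,\label{one}\\
\E_\infty\big[e^{2\re L_K(\theta)+2\re L_K(\theta')}\,\Xi(\theta')\big]&\lesssim K^2\min\Big(\frac{\ell^4}{|\theta-\theta'|},\,Ke^{-\ell^{1/4}}\Big).\label{two}
\end{align}
\end{lemma}

\begin{proof}
Tilt $\PP_\infty$ by $e^{2\re L_K(\theta)}$. By \eqref{mean} and \eqref{trig}, the mean of $w_k(\theta)$ becomes $\sum_{m\leq k}m^{-1}\cos2m\theta+O(1)\geq-O(1)$. The centred sequence $(w_k)_{k\in\mathcal K}$ is a Brownian motion observed at the times $4\sum_{m\leq k}m^{-1}\cos^2m\theta$, which are at most $4$ apart. Choose $k_*\in\mathcal K$ with $k_*\asymp\sqrt K$. By \eqref{trig}, the time elapsed up to $k_*$ and the time between $k_*$ and $K$ are both $\gtrsim\ell$.

If $\Xi_0(\theta)\neq\Xi(\theta)$, then $w_k\leq4\log\ell+1$ for all $k$, and $w_K\geq-\ell^{1/4}$. Except with probability $O(1/\ell)$, the Brownian motion varies by at most $\log\ell$ between consecutive observations. By the reflection principle, the constraints for $k\leq k_*$ thus have probability $O(\ell^{-1/2}\log\ell)$. Given the path up to $k_*$, the probability that $-\ell^{1/4}\leq w_K\leq4\log\ell+1$ is $O(\ell^{-1/4})$. This proves \eqref{one}.

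The second bound in \eqref{two} follows from \eqref{mean} and $\Xi e^{2\re L_K}\lesssim K^2e^{-\ell^{1/4}}$. For the first, let $k$ be the largest element of $\mathcal K$ with $k|\theta-\theta'|\leq\pi$, and use $\Xi e^{2\re L_k}\lesssim k^2\ell^4$ at $\theta'$. The covariance of $\re L_K(\theta)$ and $\re(L_K-L_k)(\theta')$ is $O(1)$ by \eqref{trig}, because $\|\theta+\theta'\|\geq|\theta-\theta'|$. The expectation is therefore $\lesssim k^2\ell^4\cdot K\cdot K/k$.
\end{proof}

\subsection{Degrees close to $R$}

\begin{proposition}\label{abel}
Fix $t_1,t_2>0$ and let $\rho_i=e^{-t_i/n}$. Uniformly for $R/\ell\leq n\leq R\ell^6$,
\begin{align*}
\E_N\Big[\one_{\mathcal E}\Big|(1-\rho_1\rho_2)\sum_{r\geq0}(\rho_1\rho_2)^rh_r^2-T\Big|\Big]&=o(\ell^{-1/2}),\\
\E_N\Big[\one_{\mathcal E}\Big|\frac1n\sum_{a+b=n}\rho_1^a\rho_2^b\,h_ah_b\Big|\Big]&=o(\ell^{-1/2}).
\end{align*}
\end{proposition}

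\begin{proof}
The two sums equal $\re\frac1\pi\int_0^\pi\phi(\theta)F(\rho_1e^{i\theta})F(\rho_2e^{i\epsilon\theta})d\theta$, with $(\epsilon,\phi)=(-1,1)$ and $(\epsilon,\phi)=(1,e^{-in\theta})$ respectively. We separate low and high frequencies by setting
\[
P(\theta)=e^{L_K(\theta)+L_K(\epsilon\theta)},\qquad H_i(\theta)=\exp\sum_{m>K}\frac{p_m\rho_i^me^{im\theta}}m,\qquad H(\theta)=H_1(\theta)H_2(\epsilon\theta).
\]
Let $H_\star=\exp\sum_{m>K}(\rho_1\rho_2)^m/m$ if $\epsilon=-1$, and $H_\star=1$ if $\epsilon=1$. We have $|P|=e^{2\re L_K}$, $|H|\leq|H_1|^2+|H_2|^2$ and $\ell^{11}\leq n/K\leq2\ell^{18}$. As in \eqref{mean},
\begin{equation}\label{high}
\E_\infty|H_i(\theta)|^2\lesssim n/K,\qquad H_\star\lesssim n/K.
\end{equation}
Under $\PP_\infty$, the $H_i$ are independent of $P$, $\Xi_0$ and $\Xi$. Each $H_i(\theta)$ is a value of $F$ times the exponential of a linear form in $p_1,\dots,p_K$. So Lemma \ref{transfer} allows us to replace $\E_N$ by $\E_\infty$ in the averages below, with negligible error. In particular $\E_N|PH|\lesssim n$.

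\emph{Main terms.} On $\mathcal E$, the polynomial $\sum_{m\leq K}p_mz^m/m$ is bounded by $\ell^2$ in the unit disc. Its derivative is then bounded by $K\ell^2$ there, and the polynomial itself is bounded by $e\ell^2$ on $|z|=e^{1/K}$. The bound on the derivative gives
\[
F(\rho_1e^{i\theta})F(\rho_2e^{i\epsilon\theta})=P(\theta)H(\theta)\big(1+O(\ell^{-9})\big),
\]
and the error is acceptable.

Suppose that $H$ is replaced by $H_\star$. For $\epsilon=-1$ we have $(1-\rho_1\rho_2)H_\star=\kappa_K^{-1}(1+O(K/n))$, so we obtain $T(1+O(K/n))$, and $\E_NT\lesssim1$. For $\epsilon=1$ we obtain the $n$-th Taylor coefficient of $\exp(2\sum_{m\leq K}p_mz^m/m)$, whose modulus is at most $\exp(2e\ell^2-n/K)$ on $\mathcal E$. It remains to prove that
\begin{equation}\label{goal}
\E_N\Big[\one_{\mathcal E}\Big|\int_0^\pi\phi P(H-H_\star)\,d\theta\Big|\Big]=o(n\ell^{-1/2}).
\end{equation}

\emph{First moment.} Let $\delta=\ell^8/K$ and $J=[\delta,\pi-\delta]$. The complement of $J$ contributes $O(n\delta)$. On $\mathcal E$ we insert $1=(\Xi_0-\Xi)+\Xi$ in the integral over $J$. By \eqref{one} and \eqref{high}, the term $\Xi_0-\Xi$ contributes $O(n\ell^{-3/4}\log\ell)$.

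\emph{Second moment.} Put $\beta_m(\theta)=\rho_1^me^{im\theta}+\rho_2^me^{i\epsilon m\theta}$. Then
\begin{align*}
\E_\infty H(\theta)&=\exp\sum_{m>K}\frac{\beta_m(\theta)^2-2\eta_m\beta_m(\theta)}{2m},\\
\E_\infty\big[H(\theta)\overline{H(\theta')}\big]&=\E_\infty H(\theta)\;\overline{\E_\infty H(\theta')}\;\exp\sum_{m>K}\frac{\beta_m(\theta)\overline{\beta_m(\theta')}}m .
\end{align*}
By \eqref{trig}, $\E_\infty H(\theta)=H_\star(1+O(\ell^{-8}))$ on $J$. For $\theta,\theta'\in J$, the last sum is $O(\ell^{-8})$ if $|\theta-\theta'|\geq\delta$, and it is always $O(\log\ell)$. Thus $\E_\infty[(H(\theta)-H_\star)\overline{(H(\theta')-H_\star)}]$ is $O(n^2K^{-2}\ell^{-8})$ in the first case, and always has modulus at most $\ell^{O(1)}$. With \eqref{two}, this gives
\[
\E_N\Big|\int_J\phi\,\Xi P(H-H_\star)\,d\theta\Big|^2\lesssim\frac{n^2}{K^2\ell^8}\,K^2\ell^5+\ell^{O(1)}\delta K^3e^{-\ell^{1/4}}\lesssim\frac{n^2}{\ell^3}.
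\]
The Cauchy--Schwarz inequality now yields \eqref{goal}.
\end{proof}

For random variables $Y,Y'$, we write $Y\approx Y'$ if
\[
\sqrt\ell\;\E_N\big[|Y-Y'|\,\one_{\mathcal E}\,\one_{\{\sqrt\ell\,T\leq A\}}\big]\to0\qquad\mbox{for every fixed }A>0.
\]

\begin{corollary}\label{cesaro}
Let $w$ be continuous on $[0,1]$. Uniformly for $R/\ell\leq n\leq R\ell^6$,
\[
\frac1n\sum_{r<n}w(r/n)h_r^2\approx T\int_0^1w(x)dx,\qquad\frac1n\sum_{a+b=n}w(a/n)h_ah_b\approx0 .
\]
\end{corollary}

\begin{proof}
We use Karamata's argument. Proposition \ref{abel} gives $n^{-1}\sum_re^{-jr/n}h_r^2\approx T/j$ for $j\geq1$. On $[0,\infty)$, the function $w\one_{[0,1)}$ lies between two finite linear combinations of the $e^{-jx}$, $j\geq1$, whose integrals are arbitrarily close. As $h_r^2\geq0$, the first claim follows.

Taking $t_1=j+1$ and $t_2=1$ gives the second claim for $w=e^{-jx}$, $j\geq0$. These functions span a dense subspace of $C[0,1]$. The approximation error is controlled by $n^{-1}\sum_{a+b=n}|h_ah_b|\leq en^{-1}\sum_re^{-r/n}h_r^2\approx eT$.
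\end{proof}

\subsection{Large degrees}

In this subsection $R=N$ and $n\geq N\ell^4$. Define
\[
D_j=\sum_{\lambda\neq e^{i\theta_j}}\min\Big(1,\frac1{n|e^{i\theta_j}-\lambda|}\Big),\qquad\Omega=2\sum_ja_j^2D_j,\qquad\widehat S=2\sum_ja_j^2e^{2i(n+N)\theta_j},
\]
where $\lambda$ runs over the eigenvalues. By \eqref{palm2} and the bound on the one-point function,
\begin{equation}\label{Omega}
\E_N\Omega\lesssim\frac{N\log n}n\lesssim\ell^{-3}.
\end{equation}

\begin{lemma}\label{large}
We have $S\approx T$ and $\max_ja_j^2\approx0$. Uniformly for $n\geq N\ell^4$,
\begin{equation}\label{diag}
\frac1n\sum_{r<n}h_r^2\approx S,\qquad\frac2{n^2}\sum_{r<n}rh_r^2\approx S,\qquad\frac2{n^2}\sum_{k=1}^nk\,h_{n+k}h_{n-k}\approx-\re\widehat S .
\end{equation}
\end{lemma}

\begin{proof}
Insert \eqref{pf}, writing $h_r^2=h_r\overline{h_r}$ in the first two sums. The terms with $\lambda=\lambda'$ give the right-hand sides up to $O(S/n)$. By summation by parts, a term with $\lambda\neq\lambda'$ is
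\[
\lesssim\big(|\alpha_\lambda|^2+|\alpha_{\lambda'}|^2\big)\min\Big(1,\frac1{n|\lambda-\lambda'|}\Big).
\]
These terms add up to $O(\Omega)$, so \eqref{diag} follows from \eqref{Omega}.

Now take $n=\lceil N\ell^4\rceil$. Both \eqref{diag} and Corollary \ref{cesaro} apply, and hence $S\approx T$.

If $D_j\leq\frac12$, no minimum in $D_j$ equals $1$. At $z=(1-1/n)e^{-i\theta_j}$ we then have
\[
|F(z)|\geq n\prod_{\lambda\neq e^{i\theta_j}}\big(|e^{i\theta_j}-\lambda|+1/n\big)^{-1}\geq na_je^{-1/2}.
\]
If $D_j>\frac12$, then $a_j^2\leq\Omega$. Expanding $F^2$, we obtain
\[
\max_ja_j^2\leq\Omega+\frac e{n^2}\sum_{k\geq0}\Big(1-\frac1n\Big)^k\Big|\sum_{a+b=k}h_ah_b\Big| .
\]
For $N/\ell\leq k\leq N\ell^6$ we use Corollary \ref{cesaro}. For the other $k$ we use $\E_N|h_ah_b|\leq1$. This gives $\max_ja_j^2\approx0$.
\end{proof}

\section{Integration in $t$}\label{sec5}

\begin{proposition}\label{lawT}
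Under $\PP_N$, $\sqrt\ell\,T\Rightarrow\mathcal V$ as $R\to\infty$.
\end{proposition}

\begin{proof}
Under $\PP_\infty$ this is Proposition \ref{gauss}, since $\log K\sim\ell$. Let $f$ be smooth and compactly supported, and apply \eqref{dt} to $\Psi=f(\log(\sqrt\ell\,T))$, viewed as a function of $y_1,\dots,y_K$.

Put $u_m(\theta)=2m^{-1}\cos m\theta$. Let $[\,\cdot\,]$ denote the average over $[0,\pi]$ with density proportional to $e^{2\re L_K}$. Then
\[
\partial_m\Psi=f'\,[u_m],\qquad\partial_m\partial_k\Psi=f'\,[u_mu_k]+(f''-f')\,[u_m][u_k].
\]
An average is bounded by a maximum, so integrating \eqref{dt} over $(0,1)$ gives
\[
|\E_N\Psi-\E_\infty\Psi|\lesssim\frac1N\,\E_N\big(\max|I_1|+\max|I_2|\big),
\]
where
\[
I_1(\theta,\theta')=\sum_{m,k\leq K}k(y_{|m-k|}-y_{m+k})u_m(\theta)u_k(\theta'),\qquad I_2(\theta)=\sum_{m\leq K}Q_mu_m(\theta).
\]
The coefficient of each $y_r$ in $I_1$ is $O(\ell)$, so Lemma \ref{sup} gives $\E_N\max|I_1|\lesssim K\ell^{3/2}$.

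The terms $m\eta_m/2$ contribute at most $K$ to $|I_2|$. Let $Y(z)=\sum_{r\leq K}y_rz^r$, and let $\Pi$ be the truncation of $Y^2$ to degree $K$. The rest of $I_2$ is $2\re\int_0^1\Pi(\rho e^{i\theta})\,d\rho/\rho$. The Dirichlet kernel of order $K$ has $L^1$ norm $O(\ell)$. Hence, by Lemma \ref{sup},
\[
\E_N\max_{|z|=\rho}|\Pi(z)|\lesssim\ell\,\E_N\max_{|z|=\rho}|Y(z)|^2\lesssim\ell^2\sum_{r\leq K}r\rho^{2r}.
\]
Integrating in $\rho$ gives $\E_N\max|I_2|\lesssim K\ell^2$. Altogether $|\E_N\Psi-\E_\infty\Psi|\lesssim K\ell^2/N\leq\ell^{-10}$.
\end{proof}

By Lemma \ref{event} and Proposition \ref{lawT}, the relation $Y\approx0$ implies that $Y/T\to0$ in probability. For $R=N$, Lemma \ref{large} and \eqref{Omega} therefore give
\begin{equation}\label{lawS}
\sqrt{\log N}\,S\Rightarrow\mathcal V,\qquad\frac{\max_ja_j^2}S\to0\quad\mbox{and}\quad\frac\Omega S\to0\quad\mbox{in probability}.
\end{equation}

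\section{The typical size}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thm2}]
By the Berry--Esseen theorem, the supremum in the statement is $O(\max_jr_j/\sigma_C)$ for every curve satisfying LI. Both claims thus follow from \eqref{equi} and \eqref{lawS}.
\end{proof}

In the rest of this section, $R=\min(n,N)$.

\begin{lemma}\label{VT}
We have $V_n\approx T$.
\end{lemma}

\begin{proof}
The term $nh_n^2/e_n$ in \eqref{carre} has mean at most $1/n$. If $n\leq R\ell^4$, we apply Corollary \ref{cesaro} to the other two terms, noting that
\[
2\sum_{k=1}^nk\,h_{n+k}h_{n-k}=\sum_{a+b=2n}|a-n|\,h_ah_b.
\]
This gives $V_n\approx(2Nn+n^2)T/e_n=T$.

If $n>R\ell^4$, then $R=N$, and by Lemma \ref{large} it remains to show that $\widehat S\approx0$. Since $|\widehat S|\leq T|\widehat S/S|+|S-T|$, it suffices to prove that $\E_N|\widehat S/S|^2\to0$.

Given a configuration $\Theta$ of $N-1$ angles, let $S(\theta)$ be the value of $S$ at $\Theta\cup\{\theta\}$. Let $\widetilde S(\theta)$ be the value of $\widehat S$ there, with the term of $\theta$ omitted. Formula \eqref{palm2} gives
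\[
\E_N\Big|\frac{\widehat S}S\Big|^2=\E_N\frac{4\sum_ja_j^4}{S^2}+\frac1\pi\,\E_{N-1}\int_0^\pi e^{2i(n+N)\theta}\,\frac{\overline{\widetilde S(\theta)}}{S(\theta)^2}\,d\theta,
\qquad\frac1\pi\,\E_{N-1}\int_0^\pi\frac{d\theta}{S(\theta)}=1 .
\]
The first term on the right tends to $0$ by \eqref{lawS}. For the second, cut $[0,\pi]$ into $n+N$ equal intervals. The exponential has integral zero on each of them. Let $D(\theta)$ be the quantity $D_j$ attached to the angle $\theta$, and fix a small $\varepsilon>0$.

Suppose that an interval contains a point with $D(\theta)\leq\varepsilon$. Over this interval, the relative changes of the distances from $e^{i\theta}$ to the other eigenvalues add up to $O(\varepsilon)$. By \eqref{pf}, every $a_k$ then varies by a factor $1+O(\varepsilon)$. The integral over the interval is thus $O(\varepsilon)\int d\theta/S(\theta)$, and all such intervals together contribute $O(\varepsilon)$.

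On the other intervals $D(\theta)>\varepsilon$ everywhere. By \eqref{palm2}, they contribute at most
\[
\E_N\Big[\frac2S\sum_ja_j^2\one_{\{D_j>\varepsilon\}}\Big]\leq\E_N\min\Big(1,\frac\Omega{\varepsilon S}\Big),
\]
which tends to $0$ by \eqref{lawS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We first bound the gradients of the low frequencies. We have
\[
|\nabla L_k(\theta)|^2=\sum_j\Big|\sum_{m\leq k}2e^{im\theta}\sin m\theta_j\Big|^2=(2N+1)k+\sum_{m,m'\leq k}e^{i(m-m')\theta}(y_{|m-m'|}-y_{m+m'}).
\]
The coefficient of each $y_r$ is $O(K)$. By Lemma \ref{sup}, the quantity $\Lambda=\max_{k\in\mathcal K}\max_\theta|\nabla L_k(\theta)|$ satisfies
\begin{equation}\label{Lambda}
\E_N\Lambda^2\lesssim NK+K^2\ell^{3/2}\lesssim NK .
\end{equation}
Also $|\nabla\log T|\leq2\Lambda$, and $|\nabla\mathcal B|\leq2\Lambda$ almost everywhere.

Let $f\in C_c(\mathbb R)$, and let $\phi$ be the bounded solution of Stein's equation
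\[
\phi'(x)-x\phi(x)=f(x)-\E f(\mathcal N).
\]
Near $\pm\infty$, $\phi$ is a multiple of the Mills ratio, so $\phi'$ and $x\phi'$ are bounded too. Let $\psi\in C_c^1(0,\infty)$, and put
\[
u=h_n/\sqrt T,\qquad\Psi=\psi(\sqrt\ell\,T)\,\chi(\mathcal B+1).
\]
We apply \eqref{stein} to $\Phi=T^{-1/2}\phi(u)\Psi$, whose gradient is
\[
\nabla\Phi=T^{-1}\phi'(u)\Psi\nabla h_n+T^{-1/2}\Big(\phi(u)\nabla\Psi-\tfrac12\big(\phi(u)+u\phi'(u)\big)\Psi\nabla\log T\Big).
\]
On the support of $\Psi$, the event $\mathcal E$ holds and $T\asymp\ell^{-1/2}$. The second term is therefore $O(\ell^{1/4}\Lambda)$. By \eqref{stein}, $\E_N|\nabla h_n|^2=e_n$. The Cauchy--Schwarz inequality and \eqref{Lambda} give
\[
\E_N[u\phi(u)\Psi]=\E_N\Big[\frac{V_n}T\phi'(u)\Psi\Big]+O\Big(\ell^{1/4}\sqrt{NK/e_n}\Big).
\]
The error tends to $0$, because $NK/e_n\leq K/n\leq\ell^{-12}$. By Lemma \ref{VT}, we may replace $V_n/T$ by $1$. Using Stein's equation and Lemma \ref{event}, we conclude that
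\[
\E_N\big[(f(u)-\E f(\mathcal N))\,\psi(\sqrt\ell\,T)\big]\to0 .
\]
With Proposition \ref{lawT}, this shows that $(u,\sqrt\ell\,T)\Rightarrow(\mathcal N,\mathcal V)$, with independent components. Since $\ell^{1/4}h_n=u\,(\sqrt\ell\,T)^{1/2}$, we obtain \eqref{main}. The statement for curves follows from \eqref{equi} and the symmetry of $\mathcal N$.
\end{proof}

\section{The maximal size}\label{sec7}

We use the following case of the Fisher--Hartwig asymptotics of \cite[Theorems 1.20 and 1.25]{DIK}. Let $Y=\sum c_mp_m$ be a fixed finite sum with real coefficients, and let $\vartheta_1,\dots,\vartheta_r\in(0,\pi)$ be fixed and distinct. Put $\tau_N=G(\frac32)^2(2N)^{1/4}$. As $N\to\infty$,
\begin{equation}\label{FH}
\E_N\Big[e^Y\prod_{i}Z(\vartheta_i)\Big]\sim\E_\infty[e^Y]\;\prod_i\Big(\tau_N\,s(\vartheta_i)^{-3/4}e^{-\sum_mc_m\cos m\vartheta_i}\Big)\prod_{i<j}d(\vartheta_i,\vartheta_j)^{-1/2}.
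\end{equation}
We also need a bound which survives when the singularities merge or approach the endpoints. Bounds of this kind are due to Claeys, Glesner, Minakov and Yang \cite{CGMY}, and \eqref{cha} alone could also be obtained by inserting theirs in Cha's computation. We give a direct proof of the case that we use.

\begin{lemma}\label{dom}
Uniformly in $N\geq1$ and $\theta,\theta'\in(0,\pi)$,
\[
\E_N[Z(\theta)Z(\theta')]\lesssim N^{1/2}\big(s(\theta)s(\theta')\big)^{-3/4}d(\theta,\theta')^{-1/2}.
\]
\end{lemma}

\begin{proof}
For $0<x\leq1$ we have $|1-xe^{iu}|^2\geq x|1-e^{iu}|^2$. With $\rho=e^{-1/N}$, it follows that
\[
Z(\theta)Z(\theta')\leq e^{2+Y},\qquad Y=-\sum_m\frac{\rho^m}m(\cos m\theta+\cos m\theta')p_m .
\]
Summing the logarithmic series gives
\[
\E_\infty e^Y=(1-\rho^2)^{-1/2}\,|1-\rho^2e^{2i\theta}|^{-3/4}\,|1-\rho^2e^{2i\theta'}|^{-3/4}\prod_\pm|1-\rho^2e^{i(\theta\pm\theta')}|^{-1/2},
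\]
which satisfies the required bound. It remains to bound the determinant in \eqref{BO}. Here
\[
b(z)=\prod_{\omega\in\{\pm\theta,\pm\theta'\}}\beta(e^{i\omega}z),\qquad\beta(z)=\Big(\frac{1-\rho/z}{1-\rho z}\Big)^{1/2},\qquad\frac{\beta'(z)}{\beta(z)}=\frac{\rho\big((1-z)^2+2(1-\rho)z\big)}{2z(z-\rho)(1-\rho z)} .
\]
The $b_k$ are real, and $|b|=1$ on the unit circle. So the matrix in \eqref{BO} is real symmetric with norm at most $1$, and the determinant is at most $\exp(-\sum_{j>N}b_{2j})$.

On $|z|=\rho^{-1/2}$ we have $|\beta|\asymp1$ and $|\beta'|\lesssim1+N(1+N|\arg z|)^{-2}$. Hence $\oint|b'|\,|dz|\lesssim1$ on this circle. Cauchy's formula for $b'$ gives $|b_k|\lesssim k^{-1}e^{-k/(2N)}$ for $k\geq1$, and so $\sum_{j>N}|b_{2j}|\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
For fixed $k$, let $C_k(\theta,\theta')=\sum_{m\leq k}m^{-1}\cos m\theta\cos m\theta'$ and
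\[
\varphi_k=\frac1\pi\int_0^\pi s(\theta)^{1/4}\exp\Big(\sum_{m\leq k}\frac{y_m\cos m\theta}m-\frac12C_k(\theta,\theta)\Big)d\theta .
\]
For a kernel $W$, put $\mathcal I(W)=\pi^{-2}\iint(s(\theta)s(\theta'))^{1/4}W(\theta,\theta')\,d\theta\,d\theta'$, and note that $\mathcal I(d^{-1/2})<\infty$.

Applying \eqref{palm} twice, and using $\E_NS=1$ for the diagonal terms, we find
\[
\E_N\varphi^2=2+\frac1{\pi^2}\iint s(\theta)s(\theta')\,\E_{N-2}[Z(\theta)Z(\theta')]\,d\theta\,d\theta'.
\]
By \eqref{FH}, Lemma \ref{dom} and dominated convergence, $\E_N\varphi^2/\tau_N^2\to\mathcal I(d^{-1/2})$. Similarly,
\[
\E_N[\varphi\varphi_k]=\frac1\pi\int_0^\pi s(\theta)\,\E_{N-1}\big[Z(\theta)\,\varphi_k(\Theta\cup\{\theta\})\big]d\theta .
\]
Adding the angle $\theta$ multiplies the integrand of $\varphi_k$ at $\theta'$ by $e^{2C_k(\theta,\theta')}$, while \eqref{FH} produces a factor $e^{-C_k(\theta,\theta')}$. By Fatou's lemma, $\liminf_N\E_N[\varphi\varphi_k]/\tau_N\geq\mathcal I(e^{C_k})$. Finally, $\E_N\varphi_k^2\to\mathcal I(e^{C_k})$ by \eqref{BO2}. Therefore
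\[
\limsup_{N\to\infty}\E_N(\varphi/\tau_N-\varphi_k)^2\leq\mathcal I(d^{-1/2})-\mathcal I(e^{C_k}).
\]
As $k\to\infty$, $e^{C_k}\to d^{-1/2}$ almost everywhere, and $e^{C_k}\lesssim d^{-1/2}$ by \eqref{trig}. So the right-hand side tends to $0$.

For fixed $k$, \eqref{BO2} shows that the law of $\varphi_k$ under $\PP_N$ tends to its law under $\PP_\infty$. Under $\PP_\infty$, $(\varphi_k)$ is the $L^2$-bounded martingale defining the chaos integral. Hence
\[
\frac\varphi{\tau_N}\Rightarrow\frac1\pi\int_0^\pi s^{1/4}\,d\mathcal M_{1/\sqrt2}.
\]
Since $\varphi/\tau_N$ is bounded in $L^2$, its mean converges to
\[
\frac1\pi\int_0^\pi s(\theta)^{1/4}d\theta=\frac{2^{1/4}\,\Gamma(\frac58)\Gamma(\frac12)}{\pi\,\Gamma(\frac98)}.
\]
The theorem follows from $G(\frac32)^2=\pi G(\frac12)^2$ and \eqref{equi}.
\end{proof}

\section{Appendix}\label{app}

We state the results on multiplicative chaos that we use, and then compute the limit law of $T$ in the Gaussian model.

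\subsection{Gaussian multiplicative chaos}

Let $\mathcal X$ be a centred Gaussian field on an open interval whose covariance is $-\log|\theta-\theta'|$ plus a smooth function. Let $\mathcal X^\varepsilon$ be its convolution with a smooth compactly supported mollifier at scale $\varepsilon$.

\begin{itemize}
\item[(a)] (\cite{Ber,DRSV,JSW}; see \cite[Sections 2 and 3]{Pow}.) The following limits exist in probability for the vague topology:
\[
\mathcal M_\gamma=\lim_{\varepsilon\to0}e^{\gamma\mathcal X^\varepsilon-\frac{\gamma^2}2\E(\mathcal X^\varepsilon)^2}d\theta\quad(0<\gamma<\sqrt2),\qquad
\mathcal M_c=\lim_{\varepsilon\to0}\sqrt{\log(1/\varepsilon)}\,e^{\sqrt2\mathcal X^\varepsilon-\E(\mathcal X^\varepsilon)^2}d\theta .
\]
The measure $\mathcal M_c$ has no atoms, and $\mathcal M_\gamma/(\sqrt2-\gamma)\to\sqrt{2\pi}\,\mathcal M_c$ in the same sense as $\gamma\uparrow\sqrt2$. In the notation of \cite{Pow}, $\mathcal M_c=\sqrt{2/\pi}\,\mu'$.

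\item[(b)] (\cite[Theorem 1.1]{JS}.) Let $X_k$ and $\widetilde X_k$ be smooth centred Gaussian fields on a compact interval. Suppose that the difference of their covariances is uniformly bounded, and tends to $0$ uniformly on $|\theta-\theta'|\geq\delta$ for each $\delta>0$. If, for some constants $A_k$, the measures $A_ke^{\widetilde X_k-\E\widetilde X_k^2/2}d\theta$ converge in law to a measure without atoms, then $A_ke^{X_k-\E X_k^2/2}d\theta$ has the same limit in law.
\end{itemize}

Our field on $(0,\pi)$ is the limit $\mathcal X$ of
\[
\mathcal X_K(\theta)=\sqrt2\sum_{m\leq K}\frac{\xi_m\cos m\theta}{\sqrt m},\qquad
\E\,\mathcal X_K(\theta)\mathcal X_K(\theta')=\sum_{m\leq K}\frac{\cos m(\theta-\theta')+\cos m(\theta+\theta')}m .
\]
Its covariance is $-\log d(\theta,\theta')$. In the variable $x=\cos^2(\theta/2)$, this is $-\log|x-x'|-\log4$. Adding an independent Gaussian constant of variance $\log4$ gives the field of Remy and Zhu, up to a factor $\sqrt2$. Dividing their formula by the moments of the resulting lognormal factor, we obtain the following.

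\begin{itemize}
\item[(c)] (\cite[Theorem 1.1]{RZ}.) Let $b=\gamma/\sqrt2\in(0,1)$, $\omega>-1$, $y=b+\frac{\omega+1}{2b}$ and $p<\min(b^{-2},y/b)$. Then
\begin{equation}\label{RZ}
\E\Big(\int_0^\pi s^\omega d\mathcal M_\gamma\Big)^p=\frac{4^{\omega p-b^2p(p-1)}(2\pi)^p}{b^{b^2p}\,\Gamma(1-b^2)^p}\,
\frac{\Gamma_b(y-pb)^2\,\Gamma_b(2y-pb)\,\Gamma_b(b^{-1}-pb)}{\Gamma_b(y)^2\,\Gamma_b(2y-2pb)\,\Gamma_b(b^{-1})}.
\end{equation}
Here $\Gamma_b(x)$ is the double gamma function. It is continuous in $b,x>0$, and $\Gamma_1(x)=(2\pi)^{(x-1)/2}/G(x)$.
\end{itemize}

\subsection{The critical mass}

\begin{proposition}\label{gauss}
Under $\PP_\infty$, $\sqrt{\log K}\,T\Rightarrow\pi^{-1}\mathcal M_c((0,\pi))$ as $K\to\infty$, and the limit has the law of $\mathcal V$.
\end{proposition}

\begin{proof}
We first identify the law. By (a), $\Gamma(1-b^2)\mathcal M_\gamma\to\sqrt\pi\,\mathcal M_c$ vaguely as $b\uparrow1$. Formula \eqref{RZ} with $\omega=-\frac12$ and $p=\frac12$ shows that $\Gamma(1-b^2)\int s^{-1/2}d\mathcal M_\gamma$ is tight. So no mass escapes to the endpoints, and the total masses converge in law. Letting $b\uparrow1$ in \eqref{RZ} with $\omega=0$, we obtain for $p<1$
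\[
\E\big(\sqrt\pi\,\mathcal M_c((0,\pi))\big)^p=\frac{4^{p-p^2}\,G(\frac32)^2\,G(3-2p)}{G(\frac32-p)^2\,G(3-p)\,G(1-p)}=\Big(\frac\pi2\Big)^p\frac{\Gamma(\frac32-p)}{(1-p)\Gamma(\frac32)} .
\]
The last step uses $G(z+1)=\Gamma(z)G(z)$ and the duplication formula, according to which $G(2z)$ is a constant multiple of $2^{2z^2-3z}\pi^{-z}G(z)G(z+\frac12)^2G(z+1)$. Comparison with \eqref{V} shows that $\pi^{-1}\mathcal M_c((0,\pi))$ has the law of $\mathcal V$.

We now prove the convergence. Let $\mathcal M^K=\sqrt{\log K}\,e^{\sqrt2\mathcal X_K-\E\mathcal X_K^2}d\theta$. By \eqref{mean} and \eqref{trig}, $\pi\sqrt{\log K}\,T$ is the integral against $\mathcal M^K$ of a uniformly bounded function which tends to $1$ locally uniformly in $(0,\pi)$.

On a compact subinterval, the covariances of $\mathcal X_K$ and $\mathcal X^{1/K}$ both equal $\log\min(K,|\theta-\theta'|^{-1})+O(1)$. Both tend to $-\log d$ uniformly away from the diagonal. By (a) and (b), $\mathcal M^K\Rightarrow\mathcal M_c$ on such an interval.

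It remains to control the endpoints, and by symmetry we consider only $0$. Define $\widetilde{\mathcal M}^K$ in the same way as $\mathcal M^K$, from the stationary field with covariance $\sum_{m\leq K}m^{-1}\cos m(\theta-\theta')$. Again by (a) and (b), $\widetilde{\mathcal M}^K$ converges in law on $[0,1]$ to a finite measure without atoms. By \eqref{trig}, the stationary covariance is at most that of $\mathcal X_K$ plus a constant. Kahane's convexity inequality (see \cite{Pow}) then gives
\[
\E\min\big(1,\,W\mathcal M^K([0,\delta])\big)\leq\E\min\big(1,\,\widetilde{\mathcal M}^K([0,\delta])\big),
\]
where $W$ is an independent lognormal variable whose law does not depend on $K$ or $\delta$. The right-hand side tends to $0$ as $K\to\infty$ and then $\delta\to0$. The mass near the endpoints is therefore negligible.
\end{proof}

\end{document}
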